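\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\cO}{\mathcal O}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\sB}{\mathsf B}
\newcommand{\brho}{\boldsymbol\rho}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Absence of Singular Continuous Spectrum\\ on Free Coverings of Compact Manifolds}
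\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a self-adjoint elliptic operator $H$ on a manifold $X$, commuting with a cocompact action of a virtually free group. If $X$ is replaced by a tree and $H$ by a Jacobi matrix, the Green function solves a non-symmetric vector Dyson equation, and algebraicity of the solution rules out singular continuous spectrum. On a manifold the Dyson equation is infinite-dimensional and this argument is lost. We prove that $H$ nevertheless has no singular continuous spectrum, in every dimension and for every order. The density of states has a locally bounded density outside a closed countable set, and this density is real analytic on an open set of full measure. Schr\"odinger operators with generic potential have purely absolutely continuous spectrum. The results cover all Schottky coverings of closed surfaces. The main step turns an entropy inequality on the tree into a lower bound for a Fredholm index.
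\end{abstract}

\section{Introduction}

\subsection{Motivation}
A periodic Jacobi matrix on the universal cover of a finite graph is governed by finitely many functions. The Green functions of the forward subtrees, indexed by the directed edges of the graph, solve
\begin{equation}\label{eq.QVE}
 -\frac1{m_e(z)}=z-a_e+\sum_f S_{ef}m_f(z),
\end{equation}
where $S$ is a weighted non-backtracking matrix. Huang, Su and Xu \cite{HSX} have studied this non-symmetric Dyson equation in detail, and a local law for random lifts is given in \cite{HX}. The analysis in \cite{HSX} starts from a decomposition theorem: each spectral measure is the sum of a density and finitely many atoms. For earlier results of this kind see \cite{Ao,KLW,ABS,GK}. The decomposition rests on the fact that \eqref{eq.QVE} is a finite polynomial system. The results for quantum trees \cite{AISW,BL} also use a finite system, since a solution on a metric edge has only two Cauchy data.

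These operators are discrete models for periodic differential operators. Let $X$ be a regular covering of a closed manifold, and let $H$ be an elliptic operator lifted from the base. If the deck group is abelian, Floquet theory shows that $H$ has no singular continuous spectrum \cite{Ku}. For a class of non-abelian groups that includes free groups, Sunada \cite{Su} and Br\"uning and Sunada \cite{BS} proved that the spectrum has a band structure. Their method gives no information on the spectral type inside the bands. Some hypothesis on the group is to be expected, because singular continuous spectrum occurs on Cayley graphs of lamplighter groups. Bordenave \cite{Bo} surveys the subject, and points both to the lack of methods for absolute continuity and to the case of periodic operators on manifolds. Absolute continuity of the limiting operator is also the standing hypothesis in recent work on quantum ergodicity \cite{BLS}.

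In this paper we prove the decomposition theorem for all periodic elliptic operators whose symmetry group is virtually free. To our knowledge, singular continuous spectrum had not previously been excluded for general elliptic operators with any non-amenable symmetry group.

\subsection{Obstacles, New Ideas and Contributions}
Cutting $X$ along compact hypersurfaces turns \eqref{eq.QVE} into a recursion for operators on infinite-dimensional spaces of Cauchy data. There is no Puiseux theorem for such a system at an energy where the solution blows up. Sard's theorem is not available either, since it fails already for cubic polynomials on a Hilbert space \cite{Kup}. Keeping finitely many boundary modes gives a finite singular set for each truncation, but no control of the limit. We therefore study the blow-up directly, in three steps.

\textit{Zero flux.} Suppose that the density of states is unbounded near $E$. Normalized spectral projections then converge to the covariance of a stationary solution of $H\psi=E\psi$. A commutator estimate, in the tradition of Putnam and Kato \cite{Ka}, shows that the flux form across each cut vanishes on the space $S$ of Cauchy data of this solution. We say that $S$ is isotropic. By itself this is a weak condition, since $S$ may have infinite dimension and infinite codimension.

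\textit{Entropy and index.} The first new ingredient is that $S$ is invariant under the Cauchy integral operator $P$ of the \emph{compact} base. We obtain this by showing that a Fredholm index is nonnegative (Proposition~\ref{pro.index}). The input is a determinant inequality, Lemma~\ref{lem.entropy}. It is a Gaussian form of the inequalities of Bowen \cite{Bow} and of Backhausz and Szegedy \cite{BSz}; related determinant entropies are studied by Austin \cite{Au}. The exact identity in its proof is a version of the Bethe formula of \cite{BBGSS}. The trace computation is in the spirit of \cite{Li,ASS}. What is new is the passage from entropy to an index in infinite dimensions, where an operator inequality controls the contribution of high frequencies.

\textit{Stability.} The second new ingredient reduces the problem to finite dimensions. The algebra generated by $P$ and the projections onto the cuts contains compact operators. Their spectral subspaces are finite-dimensional and analytic in the energy. Outside a discrete set of energies, a vector in such a subspace that generates an isotropic subspace can be continued to nearby energies. Differentiating a resolvent identity along the continuation gives a resolvent bound that is uniform over all unitary twists. A theorem of Turovskii \cite{Tu} extends the bound to all of $S$, and this contradicts the existence of the stationary solution.

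The method needs compact cuts. It does not apply to the universal cover of a closed hyperbolic surface, and we prove nothing in that case.

\subsection{Preliminaries}
\paragraph{Notation}
We write $\|\cdot\|$, $\|\cdot\|_2$ and $\|\cdot\|_1$ for the operator, Hilbert--Schmidt and trace norms. Inner products are linear in the second variable. For a set $\Omega$, the symbol $\one_\Omega$ denotes multiplication by its indicator function, and $\Phi_\Omega:=\one_\Omega\Phi\one_\Omega$, regarded as an operator on $L^2(\Omega)$. Spectral projections are written $\one_I(H)$.

\paragraph{Conventions}
The vector bundle is omitted from the notation. A \emph{word} in a family of operators is a finite product of its members. Representations denoted by $\rho$ are unitary and finite-dimensional.

\paragraph{Auxiliary Results}
The first lemma is standard elliptic theory; see \cite{At} for essential self-adjointness.

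\begin{lemma}\label{lem.elliptic}
An operator $H$ satisfying Assumption \textup{(VF)} below is essentially self-adjoint on compactly supported smooth sections. If $\Omega'\Subset\Omega$, then the Sobolev norm of order $l$ of $\psi$ on $\Omega'$ is at most $C(\|\psi\|_{L^2(\Omega)}+\|H^l\psi\|_{L^2(\Omega)})$. In particular, $\one_I(H)$ has a smooth kernel for bounded $I$, and restriction to $\Omega'$ is a trace class operator on the space of $L^2$ solutions of $H\psi=z\psi$ in $\Omega$.
\end{lemma}

\begin{lemma}[Turovskii \cite{Tu}; see also \cite{ST}]\label{lem.Turovskii}
Let $K_1,\dots,K_N$ be compact operators such that every nonempty word in them has spectral radius zero. Then $\max_\alpha\|K_{\alpha_1}\cdots K_{\alpha_k}\|^{1/k}\to0$ as $k\to\infty$.
\end{lemma}

The next lemma holds because a compact semianalytic set has a finite partition into analytic manifolds on which a given coordinate has constant rank \cite[Section 4]{DM}.

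\begin{lemma}\label{lem.strata}
Let $J$ be a compact interval, let $\mathbb S$ be a Euclidean sphere, and let $Z\subset J\times\mathbb S$ be the zero set of a function that is real analytic near $J\times\mathbb S$. There is a finite set $\mathcal N\subset J$ such that every $(E,u)\in Z$ with $E\notin\mathcal N$ lies on a $C^1$ curve $z\mapsto(z,u(z))\in Z$ defined for $z$ near $E$.
\end{lemma}

\section{Main results}

\noindent\textbf{Assumption (VF).}
The group $\Gamma$ has a nontrivial free subgroup $F$ of finite index. It acts properly, cocompactly and isometrically on a connected Riemannian manifold $X$ without boundary, and on a Hermitian vector bundle over $X$. The operator $H$ is a formally self-adjoint elliptic differential operator of positive order, with smooth coefficients, that commutes with $\Gamma$.

\medskip
The group $F$ acts freely and $M:=X/F$ is a closed manifold. Let $Y$ be a relatively compact fundamental domain, and put $\tr_F\Phi:=\Tr\Phi_Y$ for an operator $\Phi$ that commutes with $F$. The \emph{density of states} is the measure
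\[
 \mu(B):=\tr_F\one_B(H).
\]
Since $\mu(B)=0$ if and only if $\one_B(H)=0$, it determines the spectral type of $H$.

For a representation $\rho:F\to U(n)$, let $H_\rho$ denote $H$ acting on $\C^n$-valued sections that are $\rho$-equivariant. It is an elliptic operator on $M$ with discrete spectrum. We write $H_1$ when $\rho$ is the trivial character.

\begin{definition}
The \emph{singular set} $\cA$ consists of those $E\in\R$ for which $\mu(I)/|I|$ is unbounded as $I$ ranges over the intervals in any neighborhood of $E$. The set of \emph{flat energies} is
\[
 \cF:=\bigcap_{\chi:F\to U(1)}\Spec H_\chi .
\]
\end{definition}

The set $\cA$ is closed, and $\cF$ is closed and discrete. Our main theorem is the following.

\begin{theorem}[Decomposition of the density of states]\label{thm.main}
Assume \textup{(VF)}. Then $\cA$ has no accumulation point outside $\cF$. In particular, $\cA$ is countable, and
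\[
 \mu=v(E)\,dE+\sum_{E\in\cA}\mu(\{E\})\,\delta_E,
\]
where $v$ is locally bounded on $\R\setminus\cA$. The operator $H$ has no singular continuous spectrum.
\end{theorem}

The atoms can be located from the compact quotient. For graphs, a more precise description is given in \cite{BGM}.

\begin{theorem}[Point spectrum]\label{thm.point}
Assume \textup{(VF)}. For every $E$ and every unitary character $\chi$,
\[
 \mu(\{E\})\le\dim\ker(H_\chi-E).
\]
Thus all eigenvalues of $H$ lie in $\cF$. If $\cF=\varnothing$, then $\cA$ is discrete and the spectrum of $H$ is purely absolutely continuous.
\end{theorem}

We turn to the regularity of the density. Let $G(z):=(H-z)^{-1}$. We call $E$ \emph{regular} if there is a sequence $z_k\to E$ in the upper half-plane along which $G(z_k)_\Omega$ is bounded for each compact $\Omega$.

\begin{theorem}[Regularity of the density]\label{thm.regularity}
Assume \textup{(VF)}. Lebesgue almost every $E$ is regular. If $E\notin\cF$ is regular, then for some integer $d\ge1$ there are convergent expansions
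\[
 v(E\pm x)=\sum_{k\ge0}c_k^\pm x^{k/d},\qquad x\downarrow0.
\]
In particular, $v$ is real analytic on an open set of full measure.
\end{theorem}

\begin{corollary}\label{cor.generic}
Let a nontrivial free group act freely, properly, cocompactly and isometrically on a connected Riemannian manifold $X$. For a residual set of $V\in C^\infty(M;\R)$, the operator $-\Delta+V$ on $X$ has purely absolutely continuous spectrum.
\end{corollary}

\begin{corollary}\label{cor.product}
Suppose that \textup{(VF)} holds with the finite index subgroup $F$ replaced by $F\times\Z^d$. Then $H$ has no singular continuous spectrum.
\end{corollary}

These results apply to Schr\"odinger operators, Hodge Laplacians and Dirac operators, for an arbitrary metric on the base. The coverings include all Schottky coverings of closed surfaces, and the universal covers of connected sums of copies of $S^1\times S^2$ and spherical space forms. By doubling, Theorem~\ref{thm.main} also applies to the Dirichlet and Neumann Laplacians on the universal cover of a compact hyperbolic surface with nonempty geodesic boundary. Appendix~\ref{app} shows that neither the atoms nor the rest of the singular set can be dropped.

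\section{The matching operator}\label{sec.matching}

Let $s_1,\dots,s_g$ be a basis of $F$. The covering $X\to M$ is induced by a map from $M$ to a bouquet of $g$ circles, which we take transverse to the midpoints of the circles. The preimages of the midpoints are disjoint closed hypersurfaces $\sigma_i$. Choose collars $U_i\cong\sigma_i\times(-1,1)$ with disjoint closures and with transverse coordinate $\tau$. Put $U:=\bigcup_iU_i$.

The lifts of the $\sigma_i$ cut $X$ into cells $xY$, $x\in F$, which are arranged like the vertices of the Cayley tree. Let $\widetilde U_i$ be the lift of $U_i$ that joins $Y$, where $\tau<0$, to $s_iY$, where $\tau>0$. It separates $X$ into two halves. Define
\[
 Y^+:=Y\cup\bigcup_{i=1}^g\bigl(\widetilde U_i\cup s_i^{-1}\widetilde U_i\bigr).
\]
Then $Y\Subset Y^+$. The part of $Y^+$ outside the $2g$ collars is called the \emph{core}. Restriction to $\widetilde U_i$ and to $s_i^{-1}\widetilde U_i$ gives maps $r_i^\pm:L^2(Y^+)\to L^2(U_i)$. We write $r^\pm:=(r_i^\pm)_i$ and $p_i:=\one_{U_i}$.

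Let $\cY(z)\subset L^2(Y^+)$ and $\cO(z)\subset L^2(U)$ be the closed subspaces of solutions of $H\psi=z\psi$. A representation $\rho$ is the same as a tuple of unitary matrices $\rho_i=\rho(s_i)$. Put
\[
 \brho:=\sum_ip_i\otimes\rho_i,\qquad
 A(\rho):=r^+-\brho\,r^-:\ \cY(z)\otimes\C^n\to\cO(z)\otimes\C^n .
\]
An element of $\cY(z)\otimes\C^n$ extends to an equivariant solution on $X$ exactly when it lies in $\ker A(\rho)$. Hence
\begin{equation}\label{eq.kernel}
 \ker A(\rho)\cong\ker(H_\rho-z).
\end{equation}

Fix a smooth function $\theta(\tau)\in[0,1]$ with $\theta=0$ for $\tau\le-1/2$ and $\theta=1$ for $\tau\ge1/2$. The commutator $W:=[H,\theta]$ is a differential operator with compact support in $U$. By Lemma~\ref{lem.elliptic}, it is trace class on $\cO(z)$. For real $z$, the \emph{flux form} on $\cO(z)$ is
\[
 \omega(j',j):=\langle j',Wj\rangle .
\]
We write $G_\rho(z):=(H_\rho-z)^{-1}$, and we use the lifts $\widetilde U_i$ to identify equivariant sections over $U$ with elements of $L^2(U)\otimes\C^n$.

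\begin{lemma}\label{lem.inverse}
If $z\notin\Spec H_\rho$, then $A(\rho)$ is invertible and $r^+A(\rho)^{-1}j=\theta j-G_\rho(z)Wj$.
\end{lemma}

\begin{proof}
Injectivity follows from \eqref{eq.kernel}. Given $j$, put $u:=G_\rho(z)Wj$. Define $\psi$ to be $-u$ on the core, and define it on the collars by
\[
 r^+\psi=\theta j-u,\qquad \brho\,r^-\psi=(\theta-1)j-u .
\]
These formulas agree near the boundary of the core. Since $(H-z)(\theta j)=Wj$, the section $\psi$ is a solution, and $A(\rho)\psi=j$.
\end{proof}

In the rest of this section, $z\notin\Spec H_1$. Define
\[
 T:=A(1)^{-1},\qquad P:=r^+T=\theta-G_1(z)W,\qquad R(\rho):=A(\rho)T=P+\brho(1-P).
\]
Here we used $r^-T=P-1$. If $z\notin\Spec H_\rho$, then $R(\rho)^{-1}=(r^+-r^-)A(\rho)^{-1}$, and Lemma~\ref{lem.inverse} gives
\begin{equation}\label{eq.Rinverse}
 PR(\rho)^{-1}j=\theta j-G_\rho(z)Wj,\qquad
 \|R(\rho)^{-1}j\|\le2\|j\|+2\|G_\rho(z)Wj\|.
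\end{equation}

\begin{definition}
A closed subspace $S\subset\cO(z)$ is \emph{invariant} if it is preserved by $P$ and by all $p_i$. For real $z$, it is \emph{isotropic} if $\omega$ vanishes on $S\times S$.
\end{definition}

\begin{lemma}\label{lem.parametrix}
Let $\rho^{-1}$ denote the tuple $(\rho_i^{-1})_i$. Then
\begin{equation}\label{eq.K}
 R(\rho)R(\rho^{-1})=1-K(\rho),\qquad K(\rho)=\sum_{\alpha=1}^NK_\alpha\otimes u_\alpha(\rho),
\end{equation}
where the $u_\alpha(\rho)$ are unitary and the $K_\alpha$ are compact operators given by fixed polynomials in $P$ and the $p_i$. If $S$ is invariant and $z\notin\Spec H_\rho$, then $R(\rho)$ maps $S\otimes\C^n$ onto itself. The set of $\rho$ with $z\notin\Spec H_\rho$ is dense in $U(n)^g$.
\end{lemma}

\begin{proof}
On $\cO(z)$ the operators $G_1(z)W$ and $\theta(1-\theta)$ are compact. Hence $P(1-P)$ and $[P,p_i]$ are compact. Direct multiplication gives
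\[
 K(\rho)=(2-\brho-\brho^{-1})P(1-P)+(\brho-1)[P,\brho^{-1}](1-P),
\]
which has the stated form. So $R(\rho)$ is Fredholm on $S\otimes\C^n$. Its index is zero, because $U(n)^g$ is connected and $R(\rho)=1$ when all $\rho_i=1$. The second assertion now follows from \eqref{eq.kernel}. The last one follows from the analytic Fredholm theorem, applied to $R(\rho)$ on $\cO(z)\otimes\C^n$.
\end{proof}

To compare different energies, fix a real $E_0\notin\Spec H_1$. The map
\begin{equation}\label{eq.trivialization}
 \iota(z):=1+(z-E_0)\sum_ip_iG_1(z)p_i
\end{equation}
commutes with each $p_i$ and sends $\cO(E_0)$ into $\cO(z)$. Exchanging $z$ and $E_0$ gives a map in the other direction, and both compositions are $1+O(|z-E_0|)$. So $\iota(z)$ is an isomorphism for $z$ in a complex disc around $E_0$. We use it to identify $\cO(z)$ with the fixed Hilbert space $\cO:=\cO(E_0)$. Then $P$, $K_\alpha$, $T$ and $W$ become holomorphic families of bounded operators on $\cO$. The form $\omega$ is the restriction to real $z$ of the holomorphic family $\langle\iota(\bar z)j',W\iota(z)j\rangle$.

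\section{Entropy and Index}

For a positive, locally trace class operator or kernel $\Phi$ that commutes with $F$, define
\[
 f(\Phi):=\log\det(1+\Phi_{Y^+})-\sum_{i=1}^g\log\det(1+\Phi_{\widetilde U_i}).
\]
The next lemma is where we use that $\Phi$ is a bounded operator on $L^2(X)$.

\begin{lemma}\label{lem.entropy}
Let $\Phi$ be an operator on $L^2(X)$ that commutes with $F$. Suppose that $0\le\Phi\le1$ and $\tr_F\Phi<\infty$. Then $f(s\Phi)\ge\tr_F(\Phi)\log(1+s)$ for all $s>0$.
\end{lemma}

\begin{proof}
\textit{Step 1: Reduction to finite range.}
Call the translates of the core and of the collars \emph{pieces}. They partition $X$. A core corresponds to a vertex of the Cayley tree and a collar to an edge. Choose a finite-dimensional subspace of $L^2$ on each piece, equivariantly, and compress $\Phi$ to their sum. Both sides of the inequality converge as the subspaces increase. We may therefore assume that each piece carries a finite-dimensional space.

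Put $\Sigma:=1+s\Phi$. Since $\log(1+sx)\ge x\log(1+s)$ on $[0,1]$, it suffices to prove
\begin{equation}\label{eq.bethe}
 \log\det\Sigma_{Y^+}-\sum_i\log\det\Sigma_{\widetilde U_i}\ge\tr_F\log\Sigma .
\end{equation}
By the Kaplansky density theorem, $\Sigma^{-1}$ is a strong limit of invariant finite range operators $Q$ with $(1+s)^{-1}\le Q\le1$. Both sides of \eqref{eq.bethe} pass to such limits. So we may assume that $Q:=\Sigma^{-1}$ has finite range.

\smallskip
\textit{Step 2: Monotonicity.}
For a finite union of pieces $B$, put $h(B):=\log\det\Sigma_B$. We use the classical determinant inequality $h(B\cup B')+h(B\cap B')\le h(B)+h(B')$. For a vertex $x$, let $B_k(x)$ be the union of the pieces within tree distance $k$ of $x$. For an edge $e=\{x,y\}$, put $B_k(e):=B_k(x)\cap B_k(y)$. With $e_i:=\{1,s_i\}$, define
\[
 f_k:=h(B_k(1))-\sum_ih(B_k(e_i)).
\]
The left side of \eqref{eq.bethe} is $f_0$. Since $B_{k+1}(e)=B_k(x)\cup B_k(y)$,
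\[
 h(B_{k+1}(e_i))\le2h(B_k(1))-h(B_k(e_i)).
\]
The set $B_{k+1}(1)$ is the union of the $2g$ sets $B_{k+1}(e)$ with $1\in e$. Any two of them intersect in $B_k(1)$, so
\[
 h(B_{k+1}(1))\le2\sum_ih(B_{k+1}(e_i))-(2g-1)h(B_k(1)).
\]
Together these inequalities give $f_{k+1}\le f_k$.

\smallskip
\textit{Step 3: Exact formula for large $k$.}
For neighbors $x,y$, let $C_{xy}$ be the union of the pieces outside $B_k(x)$ that lie in the direction of $y$. Then
\[
 B_k(x)^c=\bigsqcup_{y\sim x}C_{xy},\qquad B_k(\{x,y\})^c=C_{xy}\sqcup C_{yx}.
\]
For large $k$, the operator $Q$ does not couple different sets in either decomposition. Put $Z_{xy}:=\one_{C^c}Q(Q_C)^{-1}Q\one_{C^c}$ with $C=C_{xy}$. The Schur complement formula gives
\[
 (\Sigma_{B_k(x)})^{-1}=Q_{B_k(x)}-\sum_{y\sim x}Z_{xy},\qquad
 (\Sigma_{B_k(e)})^{-1}=Q_{B_k(e)}-Z_{xy}-Z_{yx}.
\]
If $Q$ couples two pieces, then the vertices $x$ and edges $e$ whose sets $B_k$ contain both pieces form a nonempty finite tree. A finite tree has one more vertex than it has edges. Therefore, entry by entry,
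\begin{equation}\label{eq.junction}
 \sum_x(\Sigma_{B_k(x)})^{-1}-\sum_e(\Sigma_{B_k(e)})^{-1}=Q .
\end{equation}
Apply this along the path $Q_t=1+t(Q-1)$, $\Sigma_t=Q_t^{-1}$, $0\le t\le1$. Multiplying \eqref{eq.junction} by $\dot\Sigma_t$ and taking $\tr_F$ gives
\[
 \frac{d}{dt}f_k=\tr_F(Q_t\dot\Sigma_t)=\frac d{dt}\tr_F\log\Sigma_t .
\]
Both functions vanish at $t=0$. Hence $f_0\ge f_k=\tr_F\log\Sigma$.
\end{proof}

Now let $\Phi$ be a smooth, positive semidefinite, $F$-invariant kernel on $X\times X$ with $(H-E)\Phi(\cdot,y)=0$ for all $y$. It need not define a bounded operator. Put $\Phi_*:=\Phi_{Y^+}$ and $\Phi_i:=\Phi_{\widetilde U_i}$, and define
\begin{equation}\label{eq.ranges}
 S_*:=\overline{\Ran\Phi_*}\subset\cY(E),\qquad S:=\bigoplus_i\overline{\Ran\Phi_i}\subset\cO(E).
\end{equation}
Invariance gives $r_i^\pm\Phi_*(r_i^\pm)^*=\Phi_i$. Hence $r^\pm S_*\subset S$.

\begin{proposition}\label{pro.index}
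Suppose that $\liminf_{t\downarrow0}f(\Phi/t)/\log(1/t)\ge\kappa\ge0$. Then $A(1):S_*\to S$ is Fredholm with index at least $\kappa$.
\end{proposition}

\begin{proof}
Let $q_*$ and $q$ be the orthogonal projections onto $S_*$ and $S$. By Lemma~\ref{lem.elliptic}, $\one_Yq_*$ is trace class. The operator
\[
 \Xi:=\one_{\{\tau>0\}}r^+-\one_{\{\tau<0\}}r^-
\]
restricts a section to the outer halves of the collars, up to sign. So $\Xi^*\Xi=1-\one_Y$, and $A(1)-\Xi$ depends only on the restriction to $Y$. In particular, $(A(1)-\Xi)q_*$ is trace class.

\smallskip
\textit{Step 1: Growth of the entropy.}
Put $q_*(t):=\Phi_*(\Phi_*+t)^{-1}$ and $q(t):=\bigoplus_i\Phi_i(\Phi_i+t)^{-1}$. These operators increase strongly to $q_*$ and $q$ as $t\downarrow0$. A diagonal block of the inverse of a positive operator dominates the inverse of the corresponding block. Applied to $\Phi_*+t$, this gives
\[
 r_i^\pm q_*(t)(r_i^\pm)^*\le\Phi_i(\Phi_i+t)^{-1}.
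\]
Choose an orthonormal basis $(u_k)$ of $L^2(U)$ with each $u_k$ supported in one half of one collar. Then $\Xi^*u_k=\pm(r_i^\pm)^*u_k$ for some $i$ and some sign, so
\[
 d_k(t):=\bigl\langle u_k,\bigl(q(t)-\Xi q_*(t)\Xi^*\bigr)u_k\bigr\rangle\ge0.
\]
Moreover,
\[
 -t\frac{d}{dt}f(\Phi/t)=\Tr q_*(t)-\Tr q(t)=\Tr(\one_Yq_*(t))-\sum_kd_k(t).
\]
By Fatou's lemma, the upper limit of the right side as $t\downarrow0$ is at most
\[
 \nu:=\Tr(\one_Yq_*)-\sum_kd_k(0)\in[-\infty,\infty).
\]
Integrating in $\log t$ and using the hypothesis, we get $\nu\ge\kappa$. In particular, $\sum_kd_k(0)<\infty$.

\smallskip
\textit{Step 2: Identification with the index.}
The contraction $V:=q\Xi q_*:S_*\to S$ is a trace class perturbation of $A(1)|_{S_*}$. Since $A(1)S_*\subset S$, the operator $L:=(1-q)\Xi q_*$ is trace class. We have $q_*-V^*V=q_*\one_Yq_*+L^*L$, so
\[
 \Tr(q_*-V^*V)=\Tr(\one_Yq_*)+\|L\|_2^2 .
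\]
With $C:=\Xi q_*\Xi^*$, we also have
\[
 0\le q-VV^*=(q-C)+(1-q)C+qC(1-q).
\]
The last two terms are trace class, with traces $\|L\|_2^2$ and $0$. Summing the diagonal entries in the basis $(u_k)$ gives
\[
 \Tr(q-VV^*)=\sum_kd_k(0)+\|L\|_2^2<\infty .
\]
Hence $V$ is Fredholm, and its index is $\Tr(q_*-V^*V)-\Tr(q-VV^*)=\nu$.
\end{proof}

We can now describe what happens at a singular energy.

\begin{proposition}\label{pro.singular}
Let $E\in\cA\setminus\Spec H_1$. Then there is an invariant isotropic subspace $S\subset\cO(E)$ such that
\begin{equation}\label{eq.unstable}
 \inf\bigl\{\|R(\rho)\xi\|:\ n\ge1,\ \rho\in U(n)^g,\ \xi\in S\otimes\C^n,\ \|\xi\|=1\bigr\}=0 .
\end{equation}
\end{proposition}

\begin{proof}
\textit{Step 1: The limiting kernel.}
Choose intervals $I_k$ converging to $\{E\}$ with $\mu(I_k)/|I_k|\to\infty$, and put $\Phi^{(k)}:=\one_{I_k}(H)/\mu(I_k)$. For compact $\Omega$ and every $l\geq 0$,
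\begin{equation}\label{eq.localHS}
 \|\one_\Omega H^l\one_{I_k}(H)\|_2^2\le C_{l,\Omega}\,\mu(I_k).
\end{equation}
By Lemma~\ref{lem.elliptic}, the kernels $\Phi^{(k)}$ are locally bounded with all their derivatives. Along a subsequence they converge in $C^\infty_{\rm loc}$, and hence locally in trace norm, to a kernel $\Phi$. It is positive semidefinite and $F$-invariant, and it satisfies $(H-E)\Phi(\cdot,y)=0$ and $\Tr\Phi_Y=1$. Define $S_*$ and $S$ by \eqref{eq.ranges}.

\smallskip
\textit{Step 2: Isotropy.}
Extend $\theta$ from $\widetilde U_i$ to a function $\theta_i$ on $X$, equal to $0$ on one side of the collar and to $1$ on the other. Put $W_i:=[H,\theta_i]$. Subtracting the midpoint of $I_k$ from $H$, we see that
\[
 \|\one_{I_k}(H)W_i\one_{I_k}(H)\|\le|I_k|.
\]
Together with \eqref{eq.localHS}, this gives $\|(\Phi^{(k)}W_i\Phi^{(k)})_{\widetilde U_i}\|\le C|I_k|/\mu(I_k)\to0$. Thus $\Phi_iW\Phi_i=0$ for each $i$, and $S$ is isotropic.

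\smallskip
\textit{Step 3: Invariance.}
Lemma~\ref{lem.entropy} gives $f(\Phi^{(k)}/t)\ge0$ for every $t>0$, so $f(\Phi/t)\ge0$. By Proposition~\ref{pro.index}, $A(1):S_*\to S$ has nonnegative index. It is injective because $E\notin\Spec H_1$, so it is onto. Therefore $TS=S_*$ and $PS=r^+S_*\subset S$. The projections $p_i$ preserve $S$ by definition.

\smallskip
\textit{Step 4: Approximate solutions.}
Let $(\lambda_a,\phi_a)$ be the positive eigenvalues and orthonormal eigenvectors of $\Phi_*$, and put
\[
 \psi_n:=\sum_{a\le n}\sqrt{\lambda_a}\,\phi_a\otimes e_a\in S_*\otimes\C^n .
\]
Then $\|\psi_n\|^2\to\Tr\Phi_*\ge1$. Fix $i$, and regard $a_n:=r_i^+\psi_n$ and $b_n:=r_i^-\psi_n$ as operators from $\C^n\subset\ell^2$ to $L^2(U_i)$. They converge in Hilbert--Schmidt norm to operators $a,b$ with $aa^*=bb^*=\Phi_i$. The polar decompositions of $a$ and $b$ show that $\|b^*a\|_1=\Tr\Phi_i$. Hence
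\[
 \min_{u\in U(n)}\|a_n-b_nu\|_2^2=\|a_n\|_2^2+\|b_n\|_2^2-2\|b_n^*a_n\|_1\longrightarrow0 .
\]
Taking $\rho_i$ to be the transpose of a minimizer, for each $i$, we get $\|A(\rho)\psi_n\|\to0$. Since $R(\rho)=A(\rho)T$, the vectors $T^{-1}\psi_n$ give \eqref{eq.unstable}.
\end{proof}

\section{Stability on Isotropic Subspaces}

In this section we fix a real $E_0\notin\Spec H_1$ and use the identification \eqref{eq.trivialization}. The goal is the following statement.

\begin{proposition}\label{pro.stability}
There are a neighborhood $J$ of $E_0$ and a finite set $\mathcal N\subset J$ with the following property. If $E\in J\setminus\mathcal N$ and $S\subset\cO(E)$ is invariant and isotropic, then the infimum in \eqref{eq.unstable} is positive.
\end{proposition}

We first treat a single vector that can be continued in the energy.

\begin{lemma}\label{lem.curve}
Let $y(z)\in\cO$ be a $C^1$ curve, defined for real $z$ near $E$. Suppose that each $y(z)$ belongs to an invariant isotropic subspace of $\cO(z)$. Then there is a constant $C$ such that, at the energy $E$,
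\[
 \|R(\rho)^{-1}(y(E)\otimes u)\|\le C\|u\|
\]
for all $n$, all $u\in\C^n$ and all $\rho\in U(n)^g$ with $E\notin\Spec H_\rho$.
\end{lemma}

\begin{proof}
Let $\|u\|=1$, and put $w(z):=Wy(z)\otimes u$. For $z$ near $E$ we have $z\notin\Spec H_\rho$. If $S$ is the invariant subspace that contains $y(z)$, then Lemma~\ref{lem.parametrix} shows that $PR(\rho)^{-1}(y(z)\otimes u)\in S\otimes\C^n$. By isotropy, this vector is orthogonal to $w(z)$. So \eqref{eq.Rinverse} gives
\begin{equation}\label{eq.identity}
 \langle w(z),G_\rho(z)w(z)\rangle=\langle Wy(z),\theta y(z)\rangle .
\end{equation}
The right side is a $C^1$ function that does not depend on $\rho$ or $u$. Differentiating at $z=E$, we obtain
\[
 \|G_\rho(E)w(E)\|^2+2\re\langle w'(E),G_\rho(E)w(E)\rangle=O(1).
\]
Since $\|w'(E)\|$ does not depend on $\rho$ or $u$ either, $\|G_\rho(E)w(E)\|$ is uniformly bounded. The lemma follows from the second part of \eqref{eq.Rinverse}.
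\end{proof}

The next lemma shows that finitely many words in the compact operators $K_\alpha$ of \eqref{eq.K} detect every possible instability.

\begin{lemma}\label{lem.detect}
There are an integer $L$ and a neighborhood $J$ of $E_0$ with the following property. Let $E\in J$, and let $S_1\subset S$ be invariant subspaces of $\cO(E)$. Suppose that all nonempty words of length at most $L$ in the $K_\alpha(E)$ have spectral radius at most $1/L$ on $S/S_1$. Then there is $k\le L$ such that $\|K(\rho)^k\|\le1/4$ on $(S/S_1)\otimes\C^n$ for all $n$ and $\rho$.
\end{lemma}

\begin{proof}
Otherwise, for each $L$ there is a counterexample at an energy $E_L$ with $|E_L-E_0|\le1/L$. Let $q_L$ be the orthogonal projection onto $S\ominus S_1$. If we identify the quotient with $\Ran q_L$, a word acts on it as $q_LK_{\alpha_1}q_L\cdots K_{\alpha_k}q_L$. Pass to a subsequence along which $q_L$ converges weakly to an operator $q$.

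By polar decomposition, $K_\alpha(E)=K_\alpha'(E)K_\alpha''(E)$ with compact factors that are norm continuous in $E$. Then
\[
 K''_\alpha(E_L)\,q_L\,K'_\beta(E_L)\longrightarrow K''_\alpha(E_0)\,q\,K'_\beta(E_0)
\]
in norm. The spectral radius of a product is unchanged by cyclic permutations, and it is norm continuous on compact operators. Hence every nonempty word in the operators $K_\alpha(E_0)q$ has spectral radius zero. By Lemma~\ref{lem.Turovskii}, there is $k$ such that
\[
 \|K_{\alpha_1}qK_{\alpha_2}\cdots qK_{\alpha_k}\|<\tfrac14N^{-k}
\]
at the energy $E_0$, for all indices. The same bound then holds with $q_L$ and $E_L$ for large $L$. Since $K(\rho)^k$ is a sum of $N^k$ words tensored with unitary matrices, this is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro.stability}]
\textit{Step 1: The exceptional set.}
Take $L$ and $J$ from Lemma~\ref{lem.detect}. Let $b(z)$ be one of the finitely many nonempty words of length at most $L$ in the $K_\alpha(z)$. Choose a circle centered at $0$, of radius less than $1/L$, that avoids the spectrum of $b(E_0)$. Let $e_b(z)$ be the Riesz projection of $b(z)$ for the spectrum outside this circle. We shrink $J$ to a compact interval inside a disc on which every $e_b(z)$ is holomorphic and maps $\Ran e_b(E_0)$ isomorphically onto its range. These ranges are finite-dimensional.

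Let $Z_b$ be the set of pairs $(z,u)$, with $z\in J$ and $u$ a unit vector in $\Ran e_b(E_0)$, such that
\begin{equation}\label{eq.Z}
 \omega\bigl(a(z)e_b(z)u,\ a'(z)e_b(z)u\bigr)=0
\end{equation}
for all words $a,a'$ in $P$ and the $p_i$, including the empty word. Each of these countably many equations has the form $\langle u,C(z)u\rangle=0$, with a matrix $C(z)$ holomorphic on the same disc. A sum of their squared moduli, with sufficiently small weights, is a single real analytic function with zero set $Z_b$. Let $\mathcal N$ be the union over $b$ of the finite sets given by Lemma~\ref{lem.strata}.

\smallskip
\textit{Step 2: A bound on the spectral vectors.}
Fix $E\in J\setminus\mathcal N$ and an invariant isotropic $S\subset\cO(E)$. The resolvent of a compact operator preserves its closed invariant subspaces, so $e_b(E)S\subset S$. Let $S_0\subset S$ be the linear span of the vectors $a(E)x$, where $x\in e_b(E)S$ for some $b$, and $a$ is a word in $P$ and the $p_i$.

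After scaling, such an $x\ne0$ equals $e_b(E)u$ with $(E,u)\in Z_b$. Lemma~\ref{lem.strata} gives a $C^1$ curve $(z,u(z))\in Z_b$ through this point. By \eqref{eq.Z}, the vector $e_b(z)u(z)$ generates an invariant isotropic subspace of $\cO(z)$. So Lemma~\ref{lem.curve} applies to $y(z)=a(z)e_b(z)u(z)$. By linearity, for each finite-dimensional subspace $S_2\subset S_0$ there is a constant $C$ with
\begin{equation}\label{eq.finite}
 \|R(\rho)^{-1}\xi\|\le C\|\xi\|,\qquad \xi\in S_2\otimes\C^n,\quad E\notin\Spec H_\rho .
\end{equation}

\smallskip
\textit{Step 3: Extension to $S$.}
The closure $S_1$ of $S_0$ is invariant. Each $e_b(E)$ induces the zero operator on $S/S_1$, so each $b(E)$ has spectral radius at most $1/L$ there. Let $k$ be given by Lemma~\ref{lem.detect}, and let $\pi_1$ be the orthogonal projection onto $S_1$. Then $\|(1-\pi_1)K(\rho)^k\|\le1/4$ on $S\otimes\C^n$. The finitely many coefficients of $K(\rho)^k$ are compact. Hence there is a finite-dimensional $S_2\subset S_0$ whose orthogonal projection $\pi_2$ satisfies $\|(\pi_1-\pi_2)K(\rho)^k\|\le1/4$ for all $\rho$.

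For $\xi\in S\otimes\C^n$, identity \eqref{eq.K} gives
\[
 \xi=R(\rho)R(\rho^{-1})\sum_{l<k}K(\rho)^l\xi+\pi_2K(\rho)^k\xi+(1-\pi_2)K(\rho)^k\xi .
\]
The last term lies in $S\otimes\C^n$ and has norm at most $\|\xi\|/2$. Suppose that $E\notin\Spec H_\rho$, and let $\beta<\infty$ be the norm of $R(\rho)^{-1}$ on $S\otimes\C^n$. Applying $R(\rho)^{-1}$ and using \eqref{eq.finite}, we get $\beta\le C'+\beta/2$, where $C'$ does not depend on $n$ or $\rho$. So $\|R(\rho)\xi\|\ge\|\xi\|/(2C')$. By the density statement in Lemma~\ref{lem.parametrix}, the same inequality holds for every $\rho$.
\end{proof}

\section{Proof of Theorems \ref{thm.main} and \ref{thm.point}}

Multiplying the action of $F$ on the bundle by a unitary character changes neither $H$ nor $\mu$. In this way any $H_\chi$ can be made to play the role of $H_1$.

\begin{proof}[Proof of Theorem~\ref{thm.main}]
Let $E_0\notin\cF$. By the preceding remark we may assume that $E_0\notin\Spec H_1$. Propositions~\ref{pro.singular} and~\ref{pro.stability} show that $\cA\cap J\subset\mathcal N$, so $E_0$ is not an accumulation point of $\cA$. Since $\cF$ is countable, so is $\cA$. Near each point outside $\cA$ we have $\mu(I)\le C|I|$. Thus $\mu$ has a locally bounded density outside $\cA$, and its singular part is carried by a countable set.
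\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.point}]
We may assume that $\chi=1$. Take $\Phi=\one_{\{E\}}(H)$. Lemma~\ref{lem.entropy} gives $f(\Phi/t)\ge\mu(\{E\})\log(1/t)$. By Proposition~\ref{pro.index}, $A(1):S_*\to S$ has index at least $\mu(\{E\})$. Its kernel has at least that dimension, and \eqref{eq.kernel} gives the inequality. The other assertions follow from Theorem~\ref{thm.main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.generic}]
Let $\lambda_k$ be the $k$-th eigenvalue of $H_1$. It is simple for an open dense set of potentials \cite{Al,Uh}. The condition $\lambda_k\notin\cF$ is also open. Since $\cF\subset\Spec H_1$, Theorem~\ref{thm.point} reduces the corollary to showing that this condition is dense.

Suppose instead that $\lambda_k$ is simple and belongs to $\cF$ for all $V$ in an open set. Shrink this set, and take $\chi\ne1$ close to $1$. Then $H_\chi$ has a single eigenvalue near $\lambda_k$. This eigenvalue is simple, and it equals $\lambda_k$ for all such $V$. Differentiating in $V$ shows that the normalized eigenfunctions satisfy $|\phi_\chi|=|\phi_1|$. Take $\phi_1$ real. On a ball where $\phi_1\ne0$, write $\phi_\chi=e^{i\alpha}\phi_1$. The real part of the eigenvalue equation gives $|\nabla\alpha|^2\phi_1=0$. So $\phi_\chi$ is a constant multiple of $\phi_1$ on the ball, and on all of $X$ by unique continuation. This forces $\chi=1$, a contradiction.
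\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.product}]
The Floquet transform in $\Z^d$ gives $\mu=\int\mu_\vartheta\,d\vartheta$, where $\mu_\vartheta$ is the density of states of an $F$-periodic operator on $X/\Z^d$. Let $H_{1,\vartheta}$ be the corresponding operator on the compact quotient. By Theorems~\ref{thm.main} and~\ref{thm.point}, every Lebesgue null Borel set $B$ satisfies
\[
 \mu(B)\le\int\Tr\one_B(H_{1,\vartheta})\,d\vartheta .
\]
The right side is the density of states of the $\Z^d$-periodic operator on $X/F$, which has no singular continuous part \cite{Ku}.
\end{proof}

\section{The Dyson equation and proof of Theorem \ref{thm.regularity}}

We first derive the analogue of \eqref{eq.QVE}. Let $\im z>0$. Directed edges are pairs $e=(i,\pm)$. We write $\bar e:=(i,\mp)$ and $r_e:=r_i^\pm$. Let $\Lambda_e\subset p_i\cO(z)$ consist of the solutions on $\widetilde U_i$ that extend to an $L^2$ solution on the half of $X$ on the side $\pm\tau>0$. Since $z$ is not an eigenvalue of $H$, the extension is unique and $\Lambda_e\cap\Lambda_{\bar e}=0$. For $j\in p_i\cO(z)$, put
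\[
 \Pi j:=\theta j-G(z)Wj\qquad\text{on }\widetilde U_i .
\]
Then $\Pi j\in\Lambda_{(i,-)}$ and $(1-\Pi)j\in\Lambda_{(i,+)}$. So $p_i\cO(z)=\Lambda_e\oplus\Lambda_{\bar e}$, and $\Pi$ is the projection associated with this splitting. Outside the collar, the extension of $j\in\Lambda_e$ equals $\pm G(z)Wj$.

For $\psi\in\cY(z)$, call the $\Lambda_e$-component of $r_e\psi$ \emph{outgoing} and the $\Lambda_{\bar e}$-component \emph{incoming}. If $\psi=T\xi$, the incoming data are $\cD\xi$ and the outgoing data are $(P-\Pi)\xi$, where
\[
 \cD:=P+\Pi-1 .
\]
A solution with no incoming data extends to an $L^2$ solution on $X$, so it vanishes. The extension of $j\in\Lambda_e$, restricted to the first cell that it enters and translated to $Y^+$, has incoming data $j$. Hence $\cD$ is invertible, and $\|\cD^{-1}\|$ is bounded in terms of local norms of $G(z)$. The scattering operator
\[
 \sB:=(P-\Pi)\cD^{-1}
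\]
is compact. Its blocks $\sB_{fe}:\Lambda_e\to\Lambda_f$ describe the extension from one collar to the next. In particular, there is no backtracking:
\begin{equation}\label{eq.dyson}
 \sB_{\bar ee}=0\qquad\text{for all }e .
\end{equation}
The operator $\sB=\sB(z,\Pi)$ is defined for any splitting with $\cD$ invertible, and \eqref{eq.dyson} is the \emph{Dyson equation} for $\Pi$. We call the splitting constructed above the physical solution.

Near a given splitting, the other splittings are the graphs of small operators $m_e:\Lambda_e\to\Lambda_{\bar e}$. Put $m:=\bigoplus_em_e$. The old and new data are related by ${\rm out}={\rm out}'+m\,{\rm in}'$ and ${\rm in}={\rm in}'+m\,{\rm out}'$. So in this chart the Dyson equation reads
\begin{equation}\label{eq.chart}
 \bigl[(1-\sB m)^{-1}(\sB-m)\bigr]_{\bar ee}=0,
\end{equation}
where $\sB$ is computed with the given splitting. If that splitting is a solution, the derivative of \eqref{eq.chart} at $m=0$ is $-(1-\mathcal S)$, where
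\[
 (\mathcal Sm)_e:=\sum_{f\ne\bar e}\sB_{\bar e\bar f}\,m_f\,\sB_{fe}.
\]
This is the counterpart of the stability matrix $I-m^2S$ of \cite{HSX}. When $\sB$ is compact, $\mathcal S$ is a compact operator on the Banach space of bounded $m$, because both outer factors in each term are compact.

\begin{lemma}\label{lem.S}
At the physical solution with $\im z>0$, the operator $1-\mathcal S$ is invertible.
\end{lemma}

\begin{proof}
For a non-backtracking path $\gamma$, let $\sB_\gamma$ be the product of the blocks along $\gamma$. It is the restriction of $\pm G(z)W$ to the collar at the end of the path. Paths with the same initial edge end in disjoint collars, and $G(z)W$ is Hilbert--Schmidt from $\cO(z)$ to $L^2(X)$. So $\sum_{|\gamma|=k}\|\sB_\gamma\|^2\to0$ as $k\to\infty$. Each term of $\mathcal S^k$ involves a path and its reversal. The Cauchy--Schwarz inequality therefore gives $\|\mathcal S^k\|\to0$.
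\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.regularity}]
If $C$ is Hilbert--Schmidt, then $CG(E+i\eta)C^*$ converges in norm as $\eta\downarrow0$ for almost every $E$ \cite[Section 6.1]{Ya}. Taking $C=\one_\Omega\one_I(H)$, with $\Omega$ compact and $I$ bounded, shows that almost every $E$ is regular. Now let $E\notin\cF$ be regular, with associated sequence $z_k$. We may assume that $E\notin\Spec H_1$, and we use \eqref{eq.trivialization} with $E_0=E$.

\smallskip
\textit{Step 1: Expansion of the splitting.}
The operator $W$ is compact on $\cO$. By elliptic regularity, $G(z_k)$ is locally bounded from $L^2$ to the first Sobolev space. So along a subsequence, $\Pi(z_k)$ converges in norm to a projection $\Pi_0$, and $P(E)-\Pi_0$ is compact. The operators $\cD(z_k)^{-1}$ are bounded, so the limit of $\cD(z_k)$ is invertible and $\Pi_0$ solves \eqref{eq.dyson}.

In the chart centered at $\Pi_0$, equation \eqref{eq.chart} is holomorphic in $(z,m)$, and its derivative in $m$ at $(E,0)$ is Fredholm. By Lyapunov--Schmidt reduction, its solutions near $(E,0)$ form a finite-dimensional analytic set. By Lemma~\ref{lem.S}, near each point $(z_k,\Pi(z_k))$ this set is the graph of the physical solution. So for large $k$ these points lie on the one-dimensional components of the germ. There are finitely many such components, and one of them contains infinitely many of the points. It has a Puiseux parametrization $z=E+\zeta^d$, $\Pi=\widehat\Pi(\zeta)$, with $\widehat\Pi$ holomorphic near $0$. By analytic continuation, $\Pi(z)=\widehat\Pi((z-E)^{1/d})$ on a small upper half-disc, for a suitable branch of the root.

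\smallskip
\textit{Step 2: Expansion of the density.}
Let $\varphi$ be a real smooth function supported in the interior of the core. If $w$ is supported there, then $G(z)w-G_1(z)w$ is a solution on $Y^+$. The first term has no incoming data, and the second has incoming data $\one_UG_1(z)w$. Hence
\[
 \varphi\bigl(G(z)-G_1(z)\bigr)\varphi=-\varphi\,T\cD^{-1}\one_UG_1(z)\,\varphi .
\]
The right side is a holomorphic function of $(z-E)^{1/d}$ with values in the trace class. The resolvent $G_1(z)$ is holomorphic near $E$ and self-adjoint for real $z$. By Stone's formula, the measure $\Tr(\varphi\one_{\,\cdot\,}(H)\varphi)$ has a density near $E$, equal to $\pi^{-1}$ times the imaginary part of the trace of the right side. This density has an expansion of the required form.

Finally, repeat the argument with a parallel system of cuts whose collars are disjoint from $\overline U$. Choose $\varphi_1,\varphi_2$, supported in the interiors of the two cores, with $\varphi_1^2+\varphi_2^2=1$ on $M$. The sum of the two resulting measures is $\mu$.
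\end{proof}

\appendix
\section{Counterexamples}\label{app}

\textit{Atoms occur.} Let $X$ be a Schottky covering of a closed surface of genus $g\ge2$, and let $H$ be the Hodge Laplacian on $1$-forms. There are no nonzero $L^2$ harmonic functions or $2$-forms, since $X$ has infinite volume. The $L^2$ index theorem \cite{At} then gives $\mu(\{0\})=2g-2$.

\textit{The density can be unbounded.} Let $H_0$ be one of the operators of Corollary~\ref{cor.generic}, and let $E$ be a Lebesgue point at which its density of states is positive. The operator $H:=(H_0-E)^2$ satisfies (VF) and has no eigenvalues. Its density of states satisfies $\mu([0,\lambda])\sim c\sqrt\lambda$ as $\lambda\downarrow0$, with $c>0$. So $0\in\cA$, although $0$ is not an atom.

\end{document}
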